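# The BPHZ theorem under optimal moment assumptions, and six moments for the generalised KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalised models built from a rescaled stationary mixing field converge to the BPHZ model of white noise. The tail assumption on the field is optimal, and no mixing rate, cumulant bound or spectral gap is needed. For the generalised KPZ equation driven by a finite-range field, we deduce that six moments suffice for convergence of the solutions. The exponent six cannot be lowered.

## 1. Introduction

Bailleul and Bruned [BB] prove that the BPHZ models of the generalised KPZ equation
$$\partial_tu=\partial_x^2u+f(u)\xi+g(u)(\partial_xu)^2,\qquad x\in\mathbb T,\tag{gKPZ}$$
converge when the noise is mollified Gaussian white noise. To our knowledge, the strongest results for other noises are the following.

* Chandra and Hairer [CH] treat general structures under bounds on cumulants of high order.
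* Hairer and Steele [HSt] and Bailleul and Hoshino [BH], following [LOTT], treat general structures under a spectral gap inequality. This forces exponential tails.
* Hairer and Shen [HSh] prove a central limit theorem for KPZ driven by a finite-range field with all moments. They note that a large unspecified number of moments would do. Chandra and Shen [CS] treat $g=0$ when all cumulants decay exponentially.

Sharp moment thresholds are known in simpler settings. Račkauskas and Suquet [RS] found the exact tail condition for Hölder convergence of random walks. For directed polymers, which solve a linear equation, the six-moment conjecture of [AKQ] was proved in [DZ]. A similar threshold was predicted for the lattice Anderson model in [CGP].

We prove three new results.

1. In scaled dimension $D$, the models converge with noise degree $-D/2-\kappa$ whenever the field has tails $o(t^{-D/\kappa})$ and is $\rho^*$-mixing at any rate (Theorem 1). For (gKPZ), this covers the whole subcritical range $\kappa<1/2$. The degree conditions of [CH, HSt, BH] require $\kappa<1/4$. The Gaussian case with small $\kappa$ is the convergence theorem of [BB].
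2. Solutions of (gKPZ) converge under tails $o(t^{-6})$, and in particular under six moments (Theorem 2). At this endpoint the noise need not converge in any subcritical Hölder space.
3. Both tail conditions are necessary for Poisson shot noise (Theorem 3).

We consider only white noise limits, so the coloured noises of [CH, HSt, BH] are not covered.

The proof uses the scale-by-scale expansion of the renormalisation group approach [Ku, Du, CF]. Instead of estimating cumulants, we estimate a tree with $n$ noises directly in $L^{m/n}$, even when $m/n<1$. This choice of exponents is familiar from Besov rough paths [FS]. A deterministic argument then turns these estimates into bounds on the model.

## 2. Setting and results

### Trees and models

Fix an integer scaling $\mathfrak s$ of $\mathbb R^d$. Put
$$D=\sum\mathfrak s_i,\qquad |z|=\max|z_i|^{1/\mathfrak s_i},\qquad |k|=\sum\mathfrak s_ik_i,\qquad \mu_j=2^{-j}.$$
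Balls and dilations refer to this scaling. As in [H, §5], the kernel is $K=\sum_{j\ge0}K_j$. Each $K_j$ is smooth, is supported in $B(0,\mu_j)$, annihilates polynomials up to a sufficiently high degree, and satisfies $|\partial^kK_j|\lesssim\mu_j^{\beta-D-|k|}$.

A *tree* $T$ has a root $\rho$, a multi-index $a_e$ on each edge, and $n(T)$ vertices carrying a noise. We write $e=(v,w)$ when $w$ is a child of $v$. A *subtree* is a connected set of vertices, together with its edges and noises. If $k=(k_v)$ is a polynomial decoration, set
$$|T^k|_\kappa=\sum_e\beta_e+|k|-n(T)(D/2+\kappa),\qquad \beta_e=\beta-|a_e|.$$
We also use this notation with other numbers in place of $\kappa$.

Fix $0<\kappa<D/2$ and a truncated regularity structure of such trees [BHZ], graded by $|\cdot|_\kappa$. As usual, $\mathcal I_aX^k=0$, and we exclude the countably many $\kappa$ for which some $\mathcal I_a\tau\neq 0$ has integer degree. Let $\mathfrak T$ be the finite family obtained from the undecorated basis trees by taking subtrees and deleting noises. We assume:

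**(S)** If $S$ is a subtree of $T\in\mathfrak T$ and $e=(v,w)$ has $v\in S$, $w\notin S$, then $|S|_\kappa+\beta_e>0$.

This says that grafting a noise onto $S$ along $e$ gives a tree of higher degree than the noise $\Xi$. It holds for (gKPZ) for all $\kappa<1/2$, as checked in §6.

Taking $S$ to be a single vertex shows that $\beta_e>0$. Removing a leaf shows that every $T\in\mathfrak T$ with an edge satisfies
$$|T|_\kappa>-D/2-\kappa,\qquad |T|_0>-D/2.\tag{1}$$
For such $T$, let $h(T)$ be the least integer $h\ge0$ with $|T|_0+h>0$, and put
$$\mathcal K(T)=\{k:\ k_\rho=0,\ |k|<h(T)\}.$$

Let $\zeta$ be a smooth function, and let $\ell(T^k)$, $k\in\mathcal K(T)$, be constants. For a smooth function $\Psi$ of the vertex positions $(z_v)$, define
$$L[\mathbf 1](\Psi|y)=\Psi(y),\qquad L[\Xi](\Psi|y)=\zeta(y)\Psi(y),$$
$$L[T](\Psi|y)=\sum_{k\in\mathcal K(T)}\frac{\ell(T^k)}{k!}\,\partial^k\Psi(y,\dots,y)\quad\text{if $T$ has an edge}.$$
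The renormalised model $Z=(\Pi,\Gamma)$ associated with $(\zeta,\ell)$ satisfies, for $\tau=T^k$,
$$\Pi_x\tau(y)=\sum_{S\ni\rho}L[S]\Big(\bigotimes_{v\in S}(\cdot-x)^{k_v}\prod_{e=(v,w),\,w\notin S}\Pi_x\mathcal I_{a_e}\tau_w\ \Big|\ y\Big),\tag{2}$$
$$\Pi_x\mathcal I_a\tau=(1-\mathsf P_x^{\alpha})(\partial^aK*\Pi_x\tau),\qquad\alpha=|\mathcal I_a\tau|_\kappa.$$
Here $S$ runs over subtrees, $\tau_w$ is the branch rooted at $w$, and $\mathsf P_x^\alpha$ takes the Taylor polynomial at $x$ of degree less than $\alpha$.

This is Bruned's recursive formula ([Br], [BB, §2.1]), written using the Leibniz rule. Extractions that leave a noise behind do not contribute, because by (1) they have positive $|\cdot|_0$-degree.

Define $\mathbf\Pi$ by the same recursion, with $x=0$ and without Taylor subtractions. For centred stationary $\zeta$, the *BPHZ constants* are determined recursively by
$$\mathbb E\,\mathbf\Pi T^k(0)=0,\qquad k\in\mathcal K(T).\tag{3}$$
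They vanish on planted trees, since $K$ annihilates polynomials. They do not depend on $\kappa$, and for small $\kappa$ they give the usual BPHZ model.

### The noise

Let $\varepsilon\to0$ along a sequence. Let $\eta_\varepsilon$ be smooth, centred, stationary random fields, and put
$$\zeta_\varepsilon(z)=\varepsilon^{-D/2}\eta_\varepsilon(z/\varepsilon),\qquad Y_\varepsilon=\sup_{B(0,1)}|\eta_\varepsilon|.$$
We allow $\zeta_\varepsilon$ to be 1-periodic in some coordinates. In that case, distances in (M) below are taken in the quotient, and the white noise $\xi$ is periodic. Our assumptions are:

* **(M)** $\mathfrak m(R)\to0$ as $R\to\infty$. Here $\mathfrak m(R)$ is the supremum, over $\varepsilon$ and sets $A,A'$ at distance greater than $R$, of the correlations between square-integrable functions of $\eta_\varepsilon|_A$ and of $\eta_\varepsilon|_{A'}$.
* **(W)** $\zeta_\varepsilon(\varphi)\to\xi(\varphi)$ in law for every test function $\varphi$.
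* **(T$_p$)** $\lim_{t\to\infty}\sup_\varepsilon t^p\,\mathbb P(Y_\varepsilon>t)=0$.

The fields have *range one* if $\mathfrak m(1)=0$. In that case (W) follows from the classical central limit theorem, provided (T$_p$) holds with $p>2$ and the covariance integrates to one. White noise mollified with a compactly supported mollifier satisfies all the assumptions, for every $p$.

**Theorem 1.** *Assume (S), (M), (W) and (T$_p$) with $p=D/\kappa$. Then the BPHZ constants of $\zeta_\varepsilon$ are well defined. The associated models $Z_\varepsilon$ converge in law to a model $Z(\xi)$ that does not depend on the choice of the fields $\eta_\varepsilon$. If (W) holds in probability, then $Z_\varepsilon\to Z(\xi)$ in probability.*

We assume from now on that (W) holds in probability. To arrange this, apply Skorokhod's theorem to a countable dense family of test functions, and extend to all test functions by the variance bound of Lemma 5.

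Let $f,g$ be smooth and $u_0$ be Hölder continuous. Let $u$ be the BPHZ solution of (gKPZ) started from $u_0$, and let $t_*$ be its explosion time. Consider
$$\partial_tu_\varepsilon=\partial_x^2u_\varepsilon+f(u_\varepsilon)(\zeta_\varepsilon-c_\varepsilon)+g(u_\varepsilon)(\partial_xu_\varepsilon)^2+\sum_\tau\ell_\varepsilon(\tau)\Upsilon_\tau(u_\varepsilon,\partial_xu_\varepsilon),\tag{4}$$
also started from $u_0$. The $\Upsilon_\tau$ are the usual counterterms [BCCH], including symmetry factors. They are indexed by $\tau=T^k$ with $k\in\mathcal K(T)$, and these trees have at most four noises.

**Theorem 2.** *Assume (W) and one of the following.*

*(a) (M) holds, and (T$_p$) holds for some $p>6$. Take $c_\varepsilon=0$ and the BPHZ constants of $\zeta_\varepsilon$.*

*(b) The fields have range one and satisfy (T$_6$). Take the deterministic constants $c_\varepsilon\to0$ and the BPHZ constants of the truncated noise defined in §6.*

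*Then for every $\bar t>0$, we have $\sup_{[0,\bar t]\times\mathbb T}|u_\varepsilon-u|\to0$ in probability on the event $\{\bar t<t_*\}$.*

If $f,g$ and their derivatives are bounded, then $t_*=\infty$ by [SS].

For sharpness, consider the shot noise $\eta_\varepsilon=\sum_i\mathsf A_i\,\phi(\cdot-z_i)$. The $z_i$ form a unit-intensity Poisson process on the rescaled domain. The marks $\mathsf A_i$ are i.i.d., centred and of variance one, and $\phi\in C_c^\infty(B(0,1/2))$ has integral one. This field has range one.

**Theorem 3.** *For shot noise, (T$_p$) holds if $t^p\mathbb P(|\mathsf A_1|>t)\to0$. Conversely, with limits taken over all $\varepsilon\to0$:*

*(a) If $\zeta_\varepsilon\to\xi$ in law in $\mathcal C_{\rm loc}^{-D/2-\kappa}$, then $t^{D/\kappa}\mathbb P(|\mathsf A_1|>t)\to0$.*

*(b) Let $f=1$ and $g=0$. If the solutions of (4) converge in law in $C([0,1]\times\mathbb T)$ for some choice of constants, then $t^6\mathbb P(|\mathsf A_1|>t)\to0$.*

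## 3. Amplitudes and averaging

Write $L[S](\Psi)=\int L[S](\Psi|y)\,dy$ and $K_{\ge j}=\sum_{i\ge j}K_i$. For a kernel $H$ and an edge $e=(v,w)$, put $H^e=(\partial^{a_e}H)(z_v-z_w)$. If $C$ is a set of edges, let $T\setminus C$ be the set of subtrees left after deleting $C$. Define the *amplitude*
$$F_j[T]=\sum_{C\subset E(T)}\ \prod_{e\in C}K_{\ge j}^e\bigotimes_{S\in T\setminus C}L[S],\tag{5}$$
a distribution in the variables $(z_v)$.

Each term of $F_j[T](\Psi)$ is an absolutely convergent integral over the roots of the components. Indeed, $L[S]$ does not differentiate in the root of $S$. Its derivatives therefore fall only on $\Psi$ and on kernels of edges leading from $S$ to a child. By (S), their order is at most $-|S|_0<\beta_e$, and
$$\|\partial^{l+a_e}K_{\ge j}\|_{L^1}\lesssim\mu_j^{\beta_e-|l|}\qquad\text{for }|l|<\beta_e.\tag{6}$$

Let $F_j[T](\Psi|y)$ be the same expression with $z_\rho=y$ left unintegrated. Unfolding the recursion gives $\mathbf\Pi T^k(y)=F_0[T](z^k|y)$. Expanding $K_{\ge i}=K_i+K_{\ge i+1}$ gives
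$$F_i[T]-F_{i+1}[T]=\sum_{C\ne\emptyset}\ \prod_{e\in C}K_i^e\bigotimes_{S\in T\setminus C}F_{i+1}[S].\tag{7}$$

Let $\mathcal B_{j,x}$ be the set of smooth $\Psi$ that vanish unless $|z_\rho-x|\le\mu_j$ and satisfy $|\partial^l\Psi|\le\mu_j^{-D-|l|}$ for $|l|\le r$. Set
$$[A]_{j,x}=\sup_{\Psi\in\mathcal B_{j,x}}|A(\Psi)|.$$
This seminorm decreases as $r$ increases. An estimate may require a larger $r$ on its left side than on its right. This is harmless because all our inductions are finite.

Call a random distribution $A$ *$j$-local* if:

* it is a translation-covariant function of $\zeta$;
* it is supported where $\max_v|z_v-z_\rho|\lesssim\mu_j$;
* $A(\Psi)$ depends only on $\zeta$ within distance $O(\mu_j)$ of the $z_\rho$-support of $\Psi$.

The amplitude $F_j[T]$ is $j$-local. For $j$-local $A$, the law of $[A]_{j,x}$ does not depend on $x$, so we often omit $x$. We write $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm or quasi-norm, and define $J$ by $\mu_J\le\varepsilon<2\mu_J$. Implicit constants never depend on $\varepsilon$ or on scales.

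**Lemma 4.**

*(a) If the $A_S$ are $(i+1)$-local, then*
$$\Big[\prod_{e\in C}K_i^e\bigotimes_{S\in T\setminus C}A_S\Big]_{i,x}\lesssim\mu_i^{\sum_{e\in C}\beta_e}\prod_S\max_y[A_S]_{i+1,y},$$
*where $y$ runs over boundedly many deterministic points within $O(\mu_i)$ of $x$.*

*(b) Let $\iota>0$ and $j\ge J$. If $|\ell(S^k)|\lesssim\varepsilon^{|S^k|_\iota}$ for all proper subtrees $S$ of $T$, then*
$$[F_j[T]-L[T]]_{j,x}\lesssim\mu_j^{|T|_0}\Big(\mu_j^{-\iota}+\mu_j^{D/2}\sup_{B(x,O(\mu_j))}|\zeta|\Big)^{n(T)}.$$
*If the hypothesis also holds for $S=T$, then $F_j[T]$ obeys the same bound.*

*(c) Let $A$ be $j$-local, $G$ an event and $0<q<\infty$. If $\|1_GA(\Psi)\|_q\le B$ for all $\Psi\in\mathcal B_{j,y}$ with $|y-x|\le4\mu_j$, then $\|1_G[A]_{j,x}\|_q\lesssim B$.*

*Proof.* (a) For $\Psi\in\mathcal B_{i,x}$, the function $\Psi\prod K_i^e$ is smooth at scale $\mu_i$ and has size $\mu_i^{\sum\beta_e-D(|C|+1)}$. There are $|C|+1$ components. Insert a partition of unity at scale $\mu_{i+1}$ in the root of each, and apply the $A_S$ successively.

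(b) Integrate (5) from the leaves to the root using (6). A component $S$ with an edge contributes at most $\sum_k|\ell(S^k)|\mu_j^{-|k|}$. This is $\lesssim\mu_j^{|S|_\iota}$, because $|S^k|_\iota<0$ and $\mu_j\le\varepsilon$. A component $\Xi$ contributes the supremum of $|\zeta|$.

(c) Rescale to $\mu_j=1$. Multiply $\Psi$ by a cutoff equal to one near the relevant part of the support of $A$, and expand in a Fourier series on a fixed box. This gives
$$[A]_{j,x}\lesssim\sum_\omega\langle\omega\rangle^{-s}|A(\chi e_\omega)|,$$
where $\chi$ is a fixed cutoff and the $e_\omega$ are the Fourier modes. We can make $s$ arbitrarily large by increasing $r$ on the left. By hypothesis, $\|1_GA(\chi e_\omega)\|_q$ is at most $B$ times a fixed power of $\langle\omega\rangle$. Sum using the subadditivity of $\|\cdot\|_q^{q\wedge1}$. ∎

Mixing enters the proof of Theorem 1 only through the next lemma, whose argument goes back to [BS].

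**Lemma 5.** *Let $1<q<\infty$ and $i\le J$. Let $y$ run over a grid of mesh comparable to $\mu_i$ in a bounded set. Let $X_y$ be centred and depend only on $\zeta_\varepsilon$ in $B(y,O(\mu_i))$. Then*
$$\Big\|\sum X_y\Big\|_q\lesssim\Big(\sum\|X_y\|_q^q\Big)^{1/q}+1_{q>2}\Big(\sum\|X_y\|_2^2\Big)^{1/2}.$$

*Proof.* Split the grid into boundedly many classes, within each of which the balls are more than $R\varepsilon$ apart. It suffices to treat one class. Given signs $s_y$, put $X_\pm=\sum_{s_y=\pm1}X_y$, and let $\mathcal F_\pm$ be generated by the noise in the corresponding balls.

The map $X\mapsto\mathbb E[X|\mathcal F_+]-\mathbb EX$ has norm at most $\mathfrak m(R)$ on $L^2(\mathcal F_-)$. It has norm at most $2$ on $L^1$ and on $L^\infty$. By Riesz–Thorin, its norm on $L^q(\mathcal F_-)$ is at most $1/2$ for large $R$. Hence
$$\|X_+\|_q\le\|X_+-X_-\|_q+\tfrac12\|X_-\|_q,$$
and the same holds with the signs exchanged. Thus $\|\sum X_y\|_q\le4\|\sum s_yX_y\|_q$. Averaging over signs with Khintchine's inequality gives
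$$\Big\|\sum X_y\Big\|_q\lesssim\Big\|\sum X_y^2\Big\|_{q/2}^{1/2}.$$

This proves the lemma for $q\le2$. For $q>2$, use induction on $\lceil\log_2q\rceil$ and apply the case $q/2$ to $X_y^2-\mathbb EX_y^2$. When $q>4$, the term $(\sum\|X_y\|_4^4)^{1/4}$ appears, and we bound it by interpolation between $2$ and $q$. ∎

We use the lemma as follows. Let $A$ be $i$-local, let $j\le i\le J$, and put $\lambda=\mu_i/\mu_j$. Let $(\chi_y)$ be a partition of unity at scale $\mu_i$ in the variable $z_\rho$. For $\Psi\in\mathcal B_{j,x}$, the variables $X_y=A(\chi_y\Psi)$ sum to $A(\Psi)$. There are $O(\lambda^{-D})$ of them, and $|X_y|\lesssim\lambda^D[A]_{i,y}$.

Put $X^\circ=X-\mathbb EX$ if $q>1$, and $X^\circ=X$ if $q\le1$. Then
$$\Big\|\sum_yX_y^\circ\Big\|_q\lesssim\lambda^{\sigma(q)}\|[A]_i\|_q,\qquad\sigma(q)=D\min\Big\{\frac12,1-\frac1q\Big\}.\tag{8}$$
For $q>1$ this follows from Lemma 5, and for $q\le1$ from the subadditivity of $\|\cdot\|_q^q$. It remains true if $X_y$ and $[A]_{i,y}$ are both multiplied by $1_{G_y}$, where the $G_y$ are translates of an event determined by the noise in a ball of radius $O(\mu_i)$.

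If $A$ is local and integrable, stationarity defines numbers $c_k(A)$ by
$$\mathbb EA\big((z-z_\rho)^k\psi(z_\rho)\big)=c_k(A)\int\psi.$$
Condition (3) says that $c_k(F_0[T])=0$ for $k\in\mathcal K(T)$.

**Lemma 6.** *Let $T$ have an edge and let $0<q<\infty$. Put $A_j=\Lambda+\sum_{i=j}^J\Delta_i$. Here $\Lambda$ has the form $L[T]$ with deterministic coefficients $\Lambda_k$, and $\Delta_i$ is $i$-local with $\|[\Delta_i]_i\|_q\le B\mu_i^\alpha$. Assume that*
$$\alpha<|T|_0,\qquad\alpha+\sigma(q)>0,\qquad\alpha+h(T)>0,$$
*and that $c_k(A_0)=0$ for $k\in\mathcal K(T)$. Then $\|[A_j]_j\|_q\lesssim B\mu_j^\alpha$ for $j\le J$, and $|\Lambda_k|\lesssim B\varepsilon^{\alpha+|k|}$.*

*Proof.* By Lemma 4(c), it suffices to consider a fixed $\Psi\in\mathcal B_{j,x}$. By (8),
$$\|\Delta_i(\Psi)^\circ\|_q\lesssim B\mu_j^\alpha\lambda^{\alpha+\sigma(q)},$$
which decays geometrically in $i\ge j$. If $q\le1$, then $|T|_0>\alpha>0$, so $\Lambda=0$ and we are done. If $q>1$, it remains to bound $\mathbb EA_j(\Psi)$.

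Taking $\psi$ at scale $\mu_i$ gives $|c_k(\Delta_i)|\lesssim B\mu_i^{\alpha+|k|}$. For $k\in\mathcal K(T)$ the exponent is negative, so
$$|c_k(A_j)|=\Big|\sum_{i<j}c_k(\Delta_i)\Big|\lesssim B\mu_j^{\alpha+|k|}.\tag{9}$$
Taking $j=J+1$ gives the bound on $\Lambda_k$.

Now write
$$\Psi=\sum_{k\in\mathcal K(T)}\frac{(z-z_\rho)^k}{k!}\,\partial^k\Psi(z_\rho,\dots,z_\rho)+\widetilde\Psi.$$
By (9), the sum contributes $O(B\mu_j^\alpha)$ to $\mathbb EA_j(\Psi)$. Also $\Lambda(\widetilde\Psi)=0$. Near the support of $\Delta_i$, Taylor's formula gives
$$|\partial^l\widetilde\Psi|\lesssim\mu_j^{-D}\mu_i^{-|l|}\lambda^{h(T)}.$$
Hence $\mathbb E|\Delta_i(\widetilde\Psi)|\lesssim B\mu_j^\alpha\lambda^{\alpha+h(T)}$, which is summable over $i\ge j$. ∎

## 4. Moment estimates

Put $\gamma_m(T)=|T|_0+D\min\{1/2,\,1-n(T)/m\}$. We prove Theorem 1 with (T$_p$) replaced by a weaker condition, which we need in §6.

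**(T′)** There are exponents $2<m_0<m$ with $\theta:=\kappa-D/m>0$, and levels $M_\varepsilon\in[1,\infty]$, such that the following hold.

1. Every $T\in\mathfrak T$ with an edge satisfies $\gamma_{m_0}(T)>0$ and $\gamma_m(T)>n(T)\theta$.
2. We have
$$\sup_\varepsilon\|Y_\varepsilon\|_{m_0}<\infty,\qquad \mathbb P(Y_\varepsilon>M_\varepsilon)=o(\varepsilon^D),\qquad Q_\varepsilon:=\|Y_\varepsilon1_{Y_\varepsilon\le M_\varepsilon}\|_m=o(\varepsilon^{-\theta}).$$

Condition (T$_p$) with $p=D/\kappa$ implies (T′). Indeed, (1) gives
$$\gamma_p(T)=\min\{|T|_0+D/2,\ |T|_\kappa+D\}>0,$$
so item 1 holds for $m_0<p<m$ close to $p$. Take $M_\varepsilon=\varepsilon^{-\kappa}$. The first two bounds of item 2 are immediate, and integrating the tail gives $Q_\varepsilon^m=o(M_\varepsilon^{m-p})=o(\varepsilon^{-m\theta})$.

If $\mathcal K(T)\ne\emptyset$, then $\gamma_{m_0}(T)>0$ forces $n(T)<m_0$. By (5) and (6), $\mathbf\Pi T^k(0)$ is bounded by a polynomial of degree $n(T)$ in a local supremum of $|\zeta_\varepsilon|$. So the expectations in (3) exist.

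Choose $b\in(\theta,D/2-D/m]$ and $0<\iota<\min\{\theta,\min_e\beta_e\}$ such that every $T\in\mathfrak T$ with an edge satisfies
$$n(T)b<\gamma_m(T),\qquad(n(T)+1)\iota<\min\{\gamma_{m_0}(T),\ |T|_0+h(T)\}.$$
Set
$$w_j=\mu_j^{-\iota}+Q_\varepsilon(\varepsilon/\mu_j)^b,\qquad G(x,s)=\Big\{\sup_{B(x,s)}|\zeta_\varepsilon|\le\varepsilon^{-D/2}M_\varepsilon\Big\}.$$
For $j\le i\le J$ and fixed $R$, we have
$$w_i\le\lambda^{-b}w_j,\qquad\mathbb P\big(G(x,R\mu_i)^c\big)\lesssim\mu_i^D.\tag{10}$$
Finally, define $F_j^N$ like $F_j$, but with $K_i$ replaced by zero for $i\ge N$ and with the BPHZ constants $\ell^N$ of this modified kernel.

**Proposition 7.** *Assume (S), (M) and (T′). Let $T\in\mathfrak T$, $n=n(T)\ge1$ and $j,N\le J$. Then, for some $R$ depending on $T$,*
$$\big\|[F_j[T]]_j\big\|_{m_0/n}\lesssim\mu_j^{|T|_\iota},\qquad|\ell(T^k)|\lesssim\varepsilon^{|T^k|_\iota},\tag{11}$$
$$\big\|[F_j[T]-F_j^N[T]]_j\big\|_{m_0/n}\lesssim\mu_j^{|T|_\iota}(\mu_N/\mu_j)^\iota,\tag{12}$$
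$$\big\|1_{G(x,R\mu_j)}[F_j[T]]_{j,x}\big\|_{m/n}\lesssim\mu_j^{|T|_0}w_j^n.\tag{13}$$

*Proof.* We use induction on the number of edges. For trees without noise, $F_j[T]=\prod_eK^e_{\ge j}$, and the corresponding deterministic bounds follow from (6).

**The tree $\Xi$.** Here $F_j=F_j^N=\zeta_\varepsilon$, which is centred and $J$-local. Estimate (8) with $i=J$ gives (11), and (12) is trivial.

For (13), multiply each piece $X_y$ of $\zeta_\varepsilon(\Psi)$ by $1_{G(y,10\varepsilon)}$. This changes nothing on $G(x,R\mu_j)$ if $R$ is large. By Lemma 5, the centred sum has $L^m$ norm
$$\lesssim\mu_j^{-D/2}\big(1+Q_\varepsilon(\varepsilon/\mu_j)^{D/2-D/m}\big).$$
By Cauchy–Schwarz and (10), its mean is $O(\varepsilon^{-D/2}\varepsilon^{D/2})=O(1)$. Lemma 4(c) completes this case.

**Proof of (11).** Let $T$ have an edge. Put $\Delta_i=F_i[T]-F_{i+1}[T]$ for $i<J$, and $\Delta_J=F_J[T]-L[T]$. Write $q_0=m_0/n$ and $q=m/n$. For large $R'$,
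$$\|[\Delta_i]_i\|_{q_0}\lesssim\mu_i^{|T|_\iota},\qquad\|1_{G(y,R'\mu_i)}[\Delta_i]_{i,y}\|_q\lesssim\mu_i^{|T|_0}w_i^n.\tag{14}$$
For $i<J$, this follows from (7), Lemma 4(a), the induction hypothesis and Hölder's inequality, since $\sum_Sn(S)=n$. For $i=J$, it follows from Lemma 4(b). Lemma 6, with exponent $q_0$ and $\alpha=|T|_\iota$, now gives (11). The same proof applies to $F^N$, uniformly in $N$.

**Proof of (12).** We have
$$\|[\Delta_i-\Delta_i^N]_i\|_{q_0}\lesssim\mu_N^\iota\,\mu_i^{|T|_\iota-\iota}.$$
For $i<N$, telescope the tensor products in (7) and use the induction hypothesis. For $i\ge N$, use $\Delta_i^N=0$ and (14). Now apply Lemma 6 with $\alpha=|T|_\iota-\iota$.

**Proof of (13).** Fix $\Psi\in\mathcal B_{j,x}$. Put $X_{i,y}=\Delta_i(\chi_y\Psi)$ and $\bar X_{i,y}=1_{G(y,R'\mu_i)}X_{i,y}$. On $G(x,(R'+2)\mu_j)$,
$$F_j[T](\Psi)=L[T](\Psi)+\sum_{i=j}^J\sum_y\bar X_{i,y}.\tag{15}$$
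By (8), (10) and (14),
$$\Big\|\sum_y\bar X_{i,y}^\circ\Big\|_q\lesssim\lambda^{\gamma_m(T)-nb}\mu_j^{|T|_0}w_j^n,$$
which decays geometrically in $i$. If $q\le1$, then $L[T]=0$ and this suffices. Otherwise we must bound the mean of the right side of (15), and there are two cases.

*Case $q_0>1$.* The mean equals $\mathbb EF_j[T](\Psi)-\sum_{i,y}\mathbb E(X_{i,y}-\bar X_{i,y})$. By (10), (11), (14) and Hölder's inequality, its absolute value is
$$\lesssim\mu_j^{|T|_\iota}+\sum_{i\ge j}\mu_i^{|T|_\iota+D(1-1/q_0)}\lesssim\mu_j^{|T|_\iota}\le\mu_j^{|T|_0}w_j^n.$$
The sum converges because its exponent is at least $\gamma_{m_0}(T)-n\iota>0$.

*Case $q_0\le1<q$.* Here $L[T]=0$. Write $1=(1-t)/q_0+t/q$ with $t\in[0,1)$. Interpolating the two bounds in (14) gives
$$\sum_y\mathbb E|\bar X_{i,y}|\lesssim\mu_j^{|T|_0}w_j^n\,\lambda^{|T|_0-(1-t)n\iota-tnb}.$$
Since $(1-t)\sigma(q_0)+t\sigma(q)\le0$, the exponent of $\lambda$ is at least
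$$(1-t)(\gamma_{m_0}(T)-n\iota)+t(\gamma_m(T)-nb)>0.$$
So these terms are summable in $i$.

In all cases, enlarging $R$ and applying Lemma 4(c) gives (13). ∎

## 5. Convergence of the models

For compact $\mathfrak K$, put
$$\|F\|_{\mathfrak K}=\max_{T\in\mathfrak T}\ \sup_{j\ge0,\ x\in\mathfrak K}\mu_j^{-|T|_\kappa}[F_j[T]]_{j,x}.$$

**Proposition 8.** *For every compact $\mathfrak K$ there is a compact $\mathfrak K'$ with the following property. If $\|F\|_{\mathfrak K'}$ and $\|F'\|_{\mathfrak K'}$ are at most $B$, then the distance on $\mathfrak K$ between the corresponding models is at most $C_B\|F-F'\|_{\mathfrak K'}$.*

*Proof.* Fix $j$, $x$ and $\tau=T^k$. For $e=(v,w)$, put
$$U_e=\Pi_x\mathcal I_{a_e}\tau_w-\partial^{a_e}K_{\ge j}*\Pi_x\tau_w.$$
In (2), replace each $\Pi_x\mathcal I_{a_e}\tau_w$ by $U_e+\partial^{a_e}K_{\ge j}*\Pi_x\tau_w$, and expand the second summand again by (2). Iterating gives a sum indexed by a subtree $S\ni\rho$ and a set $C\subset E(S)$. By (5), it equals
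$$\Pi_x\tau(y)=\sum_{S\ni\rho}F_j[S]\Big(\bigotimes_{v\in S}(\cdot-x)^{k_v}\prod_{e=(v,w),\,w\notin S}U_e\ \Big|\ y\Big).\tag{16}$$

We show by induction on the number of edges that
$$|\Pi_x\tau(\psi)|\lesssim\mu_j^{|\tau|_\kappa}\qquad\text{for }\psi\in\mathcal B_{j,y},\quad|y-x|\lesssim\mu_j.\tag{17}$$
Let $\alpha=|\tau_w|_\kappa+\beta_e\notin\mathbb Z$ and $\phi_i=\partial^{a_e}K_i*\Pi_x\tau_w$. The induction hypothesis gives $|\partial^l\phi_i|\lesssim\mu_i^{\alpha-|l|}$ within distance $O(\mu_i)$ of $x$. Moreover,
$$U_e=\sum_{i<j}(\phi_i-\mathsf P_x^\alpha\phi_i)-\sum_{i\ge j}\mathsf P_x^\alpha\phi_i.$$
Within distance $O(\mu_j)$ of $x$, Taylor's formula bounds $\partial^l$ of the $i$-th term by a constant times
$$\mu_j^{\alpha-|l|}\,2^{-|i-j|\operatorname{dist}(\alpha,\mathbb Z)}.$$
Thus $|\partial^lU_e|\lesssim\mu_j^{\alpha-|l|}$ there. After testing (16) against $\psi$, the argument of $F_j[S]$ agrees near its support with $O(\mu_j^{|\tau|_\kappa-|S|_\kappa})$ times an element of $\mathcal B_{j,y}$. This proves (17).

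Next, $\Gamma_{xy}$ is multiplicative, and $\Gamma_{xy}\mathcal I_a\tau-\mathcal I_a\Gamma_{xy}\tau$ is a polynomial $\sum p_lX^l$. Applying $\Pi_x$ gives
$$\sum p_l(\cdot-x)^l=\Pi_y\mathcal I_a\tau-\Pi_x\mathcal I_a\Gamma_{xy}\tau.$$
Testing at scale $|x-y|\wedge1$ and using (17), we obtain inductively $|p_l|\lesssim|x-y|^{|\mathcal I_a\tau|_\kappa-|l|}$. These are the required bounds on $\Gamma$.

All the expressions used are multilinear, so telescoping gives the corresponding bounds for differences. Finally, by [H, Prop. 3.32], the model bounds and their difference versions can be checked with test functions of any fixed higher regularity $r$. ∎

**Proof of Theorem 1 under (T′).** We show that the amplitudes $F_\varepsilon$ are Cauchy in probability for each $\|\cdot\|_{\mathfrak K}$. Amplitudes without noise do not depend on $\varepsilon$, so fix $T$ with $n=n(T)\ge1$. Put
$$V_j=\mu_j^{-|T|_\kappa}\sup_{x\in\mathfrak K}[F_j[T]]_{j,x}.$$

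*Small scales.* Let $G=G(0,R_0)$ with $R_0$ large and fixed. Then $\mathbb P(G)\to1$. The supremum over $\mathfrak K$ is controlled by a maximum over $O(\mu_j^{-D})$ points. For $j\le J$, (13) therefore gives
$$\mathbb E\big[1_GV_j^{m/n}\big]\lesssim(\mu_j^\theta w_j)^m=\Big(\mu_j^{\theta-\iota}+\varepsilon^\theta Q_\varepsilon(\varepsilon/\mu_j)^{b-\theta}\Big)^m.$$
The sum over $j_0\le j\le J$ is $\lesssim\mu_{j_0}^{m(\theta-\iota)}+(\varepsilon^\theta Q_\varepsilon)^m$.

For $j>J$, Lemma 4(b) gives
$$V_j\lesssim\big(\varepsilon^{\kappa-\iota}+\varepsilon^{\kappa+D/2}\sup|\zeta_\varepsilon|\big)^n,$$
with the supremum over a fixed neighbourhood of $\mathfrak K$. A union bound shows that, on $G$, the second term in the bracket has $L^m$ norm $\lesssim\varepsilon^\theta Q_\varepsilon\to0$.

Thus $\sup_{j\ge j_0}V_j\to0$ in probability, as first $\varepsilon\to0$ and then $j_0\to\infty$.

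*The scales $j<j_0$.* By (12), it suffices to show that $F^N_{j}[T]$ converges in probability for each fixed $N$.

By (W) and (11), $\zeta_\varepsilon(\varphi)\to\xi(\varphi)$ in $L^s$ for every $s<m_0$. The Fourier expansion of Lemma 4(c) and dominated convergence improve this to $\|[\zeta_\varepsilon-\xi]_{0,x}\|_s\to0$ for each $x$.

The kernels in $F^N_j[T]$ are smooth. So $F_j^N[T]$ is a continuous polynomial function of the noise, in these seminorms, and of the constants $\ell^N$. The constants satisfy
$$\ell^N(T^k)=-c_k\big(F_0^N[T]-L^N[T]\big),$$
where $L^N$ is built from $\ell^N$. The right side involves only constants of smaller trees and fewer than $m_0$ noises. Hence the constants converge by induction, and so does $F_j^N[T]$.

Proposition 8 and completeness of the space of models now show that $Z_\varepsilon$ converges in probability. To identify the limit, interlace $(\zeta_\varepsilon)$ with mollifications of $\xi$, taking $M_\varepsilon=\infty$ for the latter. The interlaced sequence satisfies the same hypotheses, so both subsequences have the same limit. ∎

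## 6. Proof of Theorem 2

### The structure and part (a)

Here $D=3$ and $\beta_e\in\{1,2\}$. A vertex with a noise has no differentiated edges to its children, and any other vertex has at most two. Let $\operatorname{def}(T)$ be the sum, over vertices without noise, of two minus the number of such edges. Then
$$|T^k|_\kappa=n(T)(\tfrac12-\kappa)+\operatorname{def}(T)+|k|-2.\tag{18}$$
Every subtree $S$ has $n(S)\ge1$ or $\operatorname{def}(S)\ge2$. If a differentiated edge leads from $S$ to a child outside $S$, then $\operatorname{def}(S)\ge1$. This proves (S) for $\kappa<1/2$.

We use the deterministic solution theory of [H, §7] and [BCCH]. For irrational $\kappa<1/2$ and $0<\vartheta<1/2-\kappa$, it gives the following.

* **(D1)** The solution driven by the model of $(\zeta,\ell)$ solves (4) with $c_\varepsilon=0$. The counterterm $\Upsilon_{T^k}$ does not depend on $\kappa$. It is a smooth function of $u$ times $(\partial_xu)^{\operatorname{def}(T)+|k|}$, and by (18) this exponent is $0$ or $1$.
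* **(D2)** For bounded models and data bounded in $\mathcal C^\vartheta$, solutions exist for a uniform time from any starting time. They are Lipschitz functions of the model and the datum, with values in $L^\infty_t\mathcal C^\vartheta$.

We take $\vartheta$ small enough that $u_0\in\mathcal C^\vartheta$. For mollified white noise, equation (4) is the same for every $\kappa$. Hence the solution driven by $Z(\xi)$ is $u$ for every $\kappa$. Part (a) follows from Theorem 1 with an irrational $\kappa\in(3/p,1/2)$.

### Truncation

Assume (b), and write $\eta=\eta_\varepsilon$. Put $\delta=1/300$ and $M=\varepsilon^{-1/2+\delta}$, and fix an irrational $\kappa\in(\frac12-\frac\delta2,\frac12)$. Choose a smooth $\chi$ with $\chi(s)=s$ on $[-1,1]$ and $|\chi(s)|\le|s|\wedge2$. Define
$$\eta^M=M\chi(\eta/M),\qquad\tilde\eta=\eta^M-\mathbb E\eta^M,\qquad c_\varepsilon=\varepsilon^{-3/2}\,\mathbb E\eta^M.$$
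By (T$_6$), $|\mathbb E\eta^M|\lesssim M^{-5}$, so $c_\varepsilon\to0$. Let $\tilde\zeta_\varepsilon$ be the rescaling of $\tilde\eta$, and let $\ell_\varepsilon$ be its BPHZ constants.

The field $\tilde\eta$ has range one. It satisfies (W) with the same $\xi$, because $\|\eta(0)-\tilde\eta(0)\|_2\to0$. We check (T′) with $m=12$, $\theta=\kappa-1/4$, $M_\varepsilon=\infty$ and $m_0<6$ close to $6$.

1. A tree with an edge has $|T|_0\ge n(T)/2-2$, and $|T|_0\ge-1/2$ if $n(T)\le1$. Therefore $\gamma_6(T)\ge1/2$ and $\gamma_{12}(T)\ge\max\{1/2,n(T)/4\}>n(T)\theta$.
2. The local supremum of $|\tilde\eta|$ is bounded in $L^{m_0}$. Its $L^{12}$ norm is $\lesssim M^{1/2}=o(\varepsilon^{-\theta})$.

Let $\tilde u$ solve the *truncated equation*, namely (4) with $\tilde\zeta_\varepsilon$ in place of $\zeta_\varepsilon-c_\varepsilon$. By §5 and (D2), $\tilde u\to u$ in probability in $L^\infty([0,\bar t];\mathcal C^\vartheta)$ on $\{\bar t<t_*\}$.

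Take $\iota\le1/16$ in (11). By (18) and (D1), the counterterm is $\mathcal C_0(u)+\mathcal C_1(u)\partial_xu$, where
$$\mathcal C_0=O(\varepsilon^{-5/4}),\qquad\mathcal C_1=O(\varepsilon^{-3/4})\qquad\text{in }C^1_{\rm loc}.\tag{19}$$

It remains to compare $u_\varepsilon$ with $\tilde u$. Their equations differ only at *spikes*, the points where $|\eta|>M$.

### The effect of one spike

We work in microscopic coordinates, on the circle of length $1/\varepsilon$. Put $\Theta=\varepsilon^{-1/8}$, and let primes denote space derivatives.

**Lemma 9.** *On the time interval $[-\Theta,\Theta]$, consider the equation with smooth coefficients*
$$\partial_tv=v''+g(v)v'^2+\mathsf a(z,v)+\mathsf b(v)v'+f(v)\mathsf s(z),\qquad v(-\Theta,x)=\psi(\varepsilon x).$$
*Assume that:*

* *$\|\psi\|_{\mathcal C^\vartheta}\le B$;*
* *$\mathsf a$, $\mathsf b$ and their first $v$-derivatives are $O(\varepsilon^{1/4})$ for bounded $v$;*
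* *$\mathsf s$ is supported in $B(0,6)$, and $|\mathsf s|\le\omega$.*

*Let $v_0$ be the solution with $\mathsf s=0$. If $\varepsilon$ and $\omega$ are small enough, depending on $B$, then both solutions exist and*
$$\sup|v-v_0|\lesssim\omega,\qquad\|(v-v_0)(\Theta)\|_{C^1}\lesssim\varepsilon^{1/32}.$$

*Proof.* In this proof, $\|\cdot\|_q$ denotes spatial norms.

First put $s=t+\Theta$. We bootstrap the bounds $|v_0|\le B+1$ and $\|v_0'\|_\infty\le C\varepsilon^\vartheta s^{(\vartheta-1)/2}$. For suitable $C$, the heat flow of the initial datum satisfies the second bound with $C/2$. While both bounds hold, the forcing is $O(\varepsilon^{2\vartheta}s^{\vartheta-1}+\varepsilon^{1/4})$. By Duhamel's formula, its contribution to $v_0$ is $o(1)$, and its contribution to $v_0'$ is
$$O\big(\varepsilon^{2\vartheta}s^{\vartheta-1/2}+\varepsilon^{1/4}s^{1/2}\big)=o\big(\varepsilon^\vartheta s^{(\vartheta-1)/2}\big).$$
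Here we used $s\le2\Theta$ and $\vartheta<1/8$. So the bounds persist. In particular, $|v_0'|=o(\Theta^{-1/2})$ for $t\ge-36$.

The difference $\mathsf w=v-v_0$ vanishes up to time $-36$. Now put $s=t+37\ge1$. While $|\mathsf w|\le1$, we have $\partial_t\mathsf w-\mathsf w''=\mathsf r$, with
$$|\mathsf r|\lesssim|\mathsf s|+\mathsf w'^2+o(1)\big(s^{-1/2}|\mathsf w'|+s^{-1}|\mathsf w|\big).$$
This uses $\varepsilon^{1/4}=o(\Theta^{-1})$. Let $W$ be the running supremum of
$$\max_{q\in\{1,\infty\}}s^{1/4-1/(2q)}\big(\|\mathsf w\|_q+s^{1/2}\|\mathsf w'\|_q\big).$$
With $E=\omega+W^2+o(1)W$, we get
$$\|\mathsf r\|_1\lesssim Es^{-3/4},\qquad\|\mathsf r\|_\infty\lesssim Es^{-5/4}.$$

Insert these bounds in Duhamel's formula. For $q=1$, the first gives $\|\mathsf w\|_1\lesssim Es^{1/4}$ and $\|\mathsf w'\|_1\lesssim Es^{-1/4}$.

For $q=\infty$, split the time integral at $s/2$. On the earlier part, use the first bound and the $L^1\to L^\infty$ heat estimates, which apply because $s\ll\varepsilon^{-2}$. On the later part, use the second bound. This gives $\|\mathsf w\|_\infty\lesssim Es^{-1/4}$ and $\|\mathsf w'\|_\infty\lesssim Es^{-3/4}$.

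Thus $W\lesssim\omega+W^2+o(1)W$. Since $W$ starts at zero and is continuous, $W\lesssim\omega$ throughout. Finally, $\Theta^{-1/4}=\varepsilon^{1/32}$. ∎

### Restoring all the spikes

Cover the microscopic image of $[-1,\bar t+1]\times\mathbb T$ by $O(\varepsilon^{-3})$ unit balls. By (T$_6$), the quantity $\omega=\varepsilon^{1/2}(1+\sup|\eta|)$, with the supremum over this region, tends to zero in probability. Moreover, the following hold with probability tending to one.

1. At most $\varepsilon^{-6\delta}$ balls contain a spike. Their expected number is $o(\varepsilon^{-3}M^{-6})=o(\varepsilon^{-6\delta})$.
2. No spike lies within time $10\Theta$ of $0$ or of $\varepsilon^{-2}\bar t$. The probability of such a spike is $O(\Theta\varepsilon^{-1}M^{-6})$.
3. If $z$ is a spike, $z'$ lies within time $10\Theta$ of $z$, and $|z-z'|>5$, then $|\eta(z')|\le\varepsilon^{-1/4}$. By independence, the expected number of offending pairs of balls is
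$$O(\varepsilon^{-6\delta}\cdot\Theta\varepsilon^{-1}\cdot\varepsilon^{3/2})=O(\varepsilon^{3/8-6\delta}).$$

Choose a maximal family of spikes $z_1,\dots,z_\nu$ whose times $t_1<\dots<t_\nu$ lie in $[0,\varepsilon^{-2}\bar t]$ and are more than $10\Theta$ apart. Then $\nu\le\varepsilon^{-6\delta}$, and every spike in this time interval lies in some $B(z_j,5)$. The intervals $I_j=\varepsilon^2[t_j-\Theta,t_j+\Theta]$ are disjoint and contained in $(0,\bar t)$.

Discard from $\{\bar t<t_*\}$ an event of arbitrarily small probability. We may then assume that the model of $\tilde\zeta_\varepsilon$ and $\sup_{t\le\bar t}\|\tilde u(t)\|_{\mathcal C^\vartheta}$ are bounded by a deterministic constant. Iterating (D2) gives some $r_0>0$ with the following property. Solutions of the truncated equation started within distance $r_0$ of $\tilde u$, at any time, exist up to $\bar t$ and are uniformly Lipschitz in their data.

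Let $u^j$ solve (4) up to the end of $I_j$, and the truncated equation afterwards. Thus $u^0=\tilde u$ and $u^\nu=u_\varepsilon$. We claim that, from the end of $I_j$ onwards,
$$\|u^j(t)-\tilde u(t)\|_{\mathcal C^\vartheta}\le Cj\,\varepsilon^{1/32-\vartheta}.\tag{20}$$
The right side is at most $C\varepsilon^{1/32-7\delta}$, which tends to zero and so is eventually below $r_0/2$.

Suppose (20) holds for $j-1$. The solutions $u^j$ and $u^{j-1}$ agree at the start of $I_j$. On $I_j$, after rescaling and centring at $z_j$, both solve equations of the form in Lemma 9. To see this, let $\chi_j$ be a cutoff equal to one on $B(z_j,5)$ and supported in $B(z_j,6)$. Take
$$\mathsf a=\varepsilon^{1/2}(1-\chi_j)\tilde\eta\,f+\varepsilon^2\mathcal C_0,\qquad\mathsf b=\varepsilon\,\mathcal C_1,$$
and let $\mathsf s$ be $\varepsilon^{1/2}\chi_j(\eta-\mathbb E\eta^M)$ or $\varepsilon^{1/2}\chi_j\tilde\eta$, respectively. The hypotheses follow from item 3 and (19).

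Both equations have the same $v_0$. Hence $|u^j-u^{j-1}|\lesssim\omega$ on $I_j$, and their $\mathcal C^\vartheta$ distance at the end of $I_j$ is $O(\varepsilon^{1/32-\vartheta})$. The Lipschitz property propagates this last bound to time $\bar t$, with a constant independent of $j$. This proves (20).

Since $u_\varepsilon=u^j$ up to the start of $I_{j+1}$, we conclude that
$$\sup_{[0,\bar t]\times\mathbb T}|u_\varepsilon-\tilde u|\lesssim\omega+\varepsilon^{1/32-7\delta}.$$
The right side tends to zero in probability, which proves part (b). ∎

## 7. Proof of Theorem 3

We have $Y_\varepsilon\le C\sum_{i\le\mathcal N}|\mathsf A_i|$, where $\mathcal N$ is Poisson and independent of the marks. Therefore
$$t^p\,\mathbb P(Y_\varepsilon>t)\le\sum_{n\ge1}\mathbb P(\mathcal N=n)\,n\,t^p\,\mathbb P\big(|\mathsf A_1|>t/(Cn)\big).$$
Dominated convergence proves the first assertion.

For the converses, fix a test function $\varphi$ with $\int\varphi=0$ and $\int\varphi\phi\ne0$. Suppose that, for some $a>0$,
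$$\varepsilon^a\sup_z|\eta_\varepsilon(\varphi(\cdot-z))|\to0\quad\text{in probability},\tag{21}$$
where $z$ ranges over the microscopic image of a fixed ball. The supremum includes at least $c\varepsilon^{-D}$ independent copies of $|\eta_\varepsilon(\varphi)|$. Hence $\varepsilon^{-D}\,\mathbb P(|\eta_\varepsilon(\varphi)|>\varepsilon^{-a})\to0$.

With probability bounded below, exactly one Poisson point contributes to $\eta_\varepsilon(\varphi)$, and it lies close to the origin. On this event, which is independent of the marks, $|\eta_\varepsilon(\varphi)|$ is at least a constant times the absolute value of that point's mark. So (21) implies $t^{D/a}\,\mathbb P(|\mathsf A_1|>t)\to0$.

(a) The seminorm
$$N_\lambda(\zeta)=\sup_{\lambda'\le\lambda,\ |x|\le1}\lambda'^{\,D/2+\kappa}|\zeta(\varphi_x^{\lambda'})|$$
is continuous on $\mathcal C_{\rm loc}^{-D/2-\kappa}$. Since $\xi\in\mathcal C_{\rm loc}^{-D/2-\kappa/2}$, we have $N_\lambda(\xi)\to0$ almost surely as $\lambda\to0$. Convergence in law therefore gives $N_\varepsilon(\zeta_\varepsilon)\to0$ in probability. This implies (21) with $a=\kappa$.

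(b) Here the only counterterm is a constant. Let $v$ be $u_\varepsilon$ in microscopic coordinates. Since $\int\varphi=0$, the equation gives
$$\varepsilon^{1/2}\eta_\varepsilon(\varphi(\cdot-z))=\int\big(v-v(z)\big)\,(-\partial_t-\partial_x^2)\varphi(\cdot-z).$$
The right side is controlled by the modulus of continuity of $u_\varepsilon$ at scale $O(\varepsilon)$, which tends to zero in probability by tightness. This is (21) with $a=1/2$ and $D=3$. ∎
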